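\documentclass[11pt, leqno]{article}
\usepackage{amsmath, amsthm, amssymb, esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rek}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{A Finiteness Principle for Sobolev Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E\subset\R^n$ be arbitrary, and attach a closed convex set $K(x)\subset\R^d$ to each $x\in E$. For every $m\ge1$ and $1<p<\infty$ we determine when some $F\in W^{m,p}(\R^n,\R^d)$ satisfies $F(x)\in K(x)$ on $E$, quasi-everywhere if $mp\le n$. It is necessary and sufficient that the problem be solvable on every set of $k(m,n,d)$ points, by functions whose derivatives have a common majorant in $L^p$. Interpolation, nonnegative interpolation and interpolation with error bounds are special cases. For compact $K(x)$ we also give an explicit formula for the least $L^{m,p}$ semi-norm of a solution, up to a constant factor. The main new tool is a finiteness principle for fields of polynomials on a tree with arbitrary edge weights.
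\end{abstract}

\section{Introduction}

Whitney \cite{W} asked how to recognize the restrictions of smooth functions to a subset of $\R^n$. Data often come as constraints rather than as exact values, and this leads to a more general problem. Let $E\subset\R^n$, and for each $x\in E$ let $K(x)\subset\R^d$ be nonempty, closed and convex. A \textit{selection} of $K$ on $S\subset E$ is a function $F:\R^n\to\R^d$ with $F(x)\in K(x)$ for all $x\in S$. We look for selections in the Sobolev spaces defined by
\[
\|F\|_{W^{m,p}}=\Big\|\max_{0\le i\le m}|\nabla^iF|\Big\|_{L^p(\R^n)},\qquad \|F\|_{L^{m,p}}=\|\nabla^mF\|_{L^p(\R^n)}.
\]
If $mp>n$ these functions are continuous. If $mp\le n$ they are defined \textit{quasi-everywhere} (q.e.), that is, outside a set of capacity zero; see Section \ref{notation}. For $mp>n$, ``q.e.'' means ``everywhere''. If $X$ is either space, we put
\[
\|K\|_X=\inf\{\|F\|_X: F(x)\in K(x)\text{ for q.e. }x\in E\}.
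\]

\textbf{Question 1.} When is $\|K\|_X$ finite?

\textbf{Question 2.} How can $\|K\|_X$ be found, up to a factor independent of $E$ and $K$?

For $p=\infty$ the answer is the \textit{finiteness principle}: it is enough to solve the problem on each subset of $E$ of bounded cardinality. For interpolation, where $K(x)=\{f(x)\}$, this was conjectured by Brudnyi and Shvartsman (see \cite{BS}) and proved by Shvartsman for $m=2$ and by Fefferman \cite{F} for all $m$. Fefferman, Israel and Luli \cite{FIL2} proved it for convex constraints. Fefferman and Shvartsman \cite{FS} proved it for Lipschitz selections on any metric space.

For $p<\infty$ the contributions of different subsets must be combined in some other way than by a maximum. Israel \cite{I}, who constructed linear extension operators for $L^{2,p}(\R^2)$ with $p>2$, asked for a Sobolev finiteness principle. He proposed two forms for finite $E$. In the first, the $p$-th power of the trace norm is comparable to a sum of $O(\#E)$ terms $|\lambda(f)|^p$, each involving boundedly many values of $f$. In the second, it is comparable to a weighted sum of $p$-th powers of trace norms on small subsets. For $m=n=2$, the first form was proved by Shvartsman \cite{S1} when $p>2$ and by Yang, Yuan and Zhao \cite{YYZ} when $1<p<2$. The latter paper also shows that the second form is false. For $p>n$, the theory of \cite{FIL1} gives linear extension operators and trace formulas in all orders and dimensions, using auxiliary functionals of unbounded depth. For $m=1$ and $p\le n$, see \cite{VT}, which treats thick sets. All of these Sobolev results concern interpolation.

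We prove that a finiteness principle does hold, in every order and dimension, for every $1<p<\infty$, and for arbitrary convex constraints. The small problems are tied together by a common majorant.

\begin{thm}\label{main}
There is $k=k(m,n,d)$ with the following property. Let $1<p<\infty$, let $E\subset\R^n$ be arbitrary, and let $g\in L^p(\R^n)$ be nonnegative and not zero. Suppose that on each $S\subset E$ with $\#S\le k$ there is a selection $F^S$ of $K$ with
\begin{equation}\label{maj}
|\nabla^iF^S|\le g\quad\text{a.e. in }\R^n,\qquad 0\le i\le m.
\end{equation}
Then there is $F$ with $F(x)\in K(x)$ for q.e. $x\in E$ and $\|F\|_{W^{m,p}}\le C\|g\|_{L^p}$, where $C=C(m,n,d,p)$.

If $E$ is finite or all $K(x)$ are compact, the same holds for $L^{m,p}$, with \eqref{maj} assumed only for $i=m$.
\end{thm}

Conversely, a global selection $F$ serves as every $F^S$, once a set of capacity zero is removed from $E$. Thus $\|K\|_X$ is comparable to the infimum of $\|g\|_{L^p}$.

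For example, let $mp>n$ and $f:E\to[0,\infty)$. Take $K(x)=\{f(x)\}$ on $E$ and $K(x)=[0,\infty)$ off $E$. Then $f$ has a nonnegative extension in $W^{m,p}(\R^n)$ if and only if its restrictions to $k$ points have nonnegative extensions satisfying \eqref{maj} for one $g\in L^p$. We know of no earlier criterion for this problem in general order and dimension, even when $p>n$.

The condition on $k$ points can be made explicit. Let $\PP$ be the space of $\R^d$-valued polynomials on $\R^n$ of degree less than $m$. A \textit{difference} is a family $\lambda=(\lambda_x)_{x\in S}$ in $\R^d$, with $S\subset E$ and $\#S\le k$, such that $\sum_x\lambda_x\cdot P(x)=0$ for all $P\in\PP$. The \textit{$r$-clusters} of $S$ are the classes of the equivalence relation generated by $|x-y|\le r$. Let $x_U$ be the lexicographically first point of a cluster $U$. For compact $K(x)$, put
\begin{gather*}
\lambda[K]=\sum_{x\in S}\min_{z\in K(x)}\lambda_x\cdot z,\qquad
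|\lambda|_{U,r}=\max_{|\alpha|<m}\Big|\sum_{x\in U}\Big(\frac{x-x_U}{r}\Big)^\alpha\lambda_x\Big|,\\
W_\lambda=\sum_{r\in2^{\mathbb Z}}\ \sum_{r\text{-clusters }U}r^{m-n}\,|\lambda|_{U,r}\,\mathbf 1_{B(x_U,r)}.
\end{gather*}

\begin{thm}\label{formula}
Let $1<p<\infty$, let $E$ be arbitrary, and let all $K(x)$ be compact. Up to factors depending only on $m,n,d,p$, the number $\|K\|_{L^{m,p}}$ equals each of the following.
\begin{enumerate}
\item The infimum of $\|g\|_{L^p}$ over $g\ge0$ such that $\lambda[K]\le\int gW_\lambda$ for all differences supported outside some fixed set of capacity zero.
\item If $mp>n$: the least $M\ge0$ such that
\[
\sum_j\lambda_j[K]\le M\Big\|\sum_jW_{\lambda_j}\Big\|_{L^{p/(p-1)}}
\]
for every finite family of differences $\lambda_j$.
\end{enumerate}
\end{thm}

We also obtain a valid substitute for Israel's second form. The numerical weights become a partition of unity, over which one takes a supremum. Remark \ref{sup} shows that the supremum cannot be dropped.

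\begin{cor}\label{additive}
Let $E$ be finite and $mp>n$. Up to factors depending only on $m,n,d,p$, the number $\|K\|^p_{L^{m,p}}$ equals
\[
\sup_{\psi}\ \sum_{S\subset E,\ \#S\le k}\ \inf\Big\{\int|\nabla^mF|^p\,\psi_S:\ F\in L^{m,p}\text{ is a selection on }S\Big\}.
\]
The supremum is over measurable functions $\psi_S\ge0$ on $\R^n$ with $\sum_S\psi_S\le1$.
\end{cor}

All three results follow from a pointwise theorem in which $p$ does not appear. The terms used in it are defined in Section \ref{notation}.

\begin{thm}\label{weighted}
Let $w$ be an $A_1$ weight with constant $A_0$, and let $E$ be any set of points that are regular for $w$. There is $C=C(m,n,d,A_0)$ such that the following hold.
\begin{enumerate}
\item[(a)] If every $S\subset E$ with $\#S\le k$ has a selection with $|\nabla^iF^S|\le w$ for $0\le i\le m$, then $E$ has a selection with $|\nabla^iF|\le Cw$ for $0\le i\le m$.
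\item[(b)] Let $E$ be finite, or all $K(x)$ compact. If every such $S$ has a selection with $|\nabla^mF^S|\le w$, then $E$ has a selection with $|\nabla^mF|\le Cw$.
\item[(c)] Let all $K(x)$ be compact. If $\lambda[K]\le\int wW_\lambda$ for every difference $\lambda$, then $E$ has a selection with $|\nabla^mF|\le Cw$.
\end{enumerate}
\end{thm}

The case $w=1$ of (a) is the $C^{m-1,1}$ theorem of \cite{FIL2}. For $m=1$, the bound $|\nabla F|\le w$ is essentially a Lipschitz condition in a weighted metric, so that case is close to \cite{FS}. The idea of treating a Sobolev space with $p>n$ as a union of weighted Lipschitz spaces is due to Shvartsman \cite{S2}.

We now describe the proof. At scale $r$ near $x$, the $i$-th derivatives of a selection may change by about $r^{m-i}\fint_{B(x,r)}w$. For $w=1$ all these tolerances decrease with $r$, and the $C^m$ theory relies on this. For a general weight some increase while others decrease, and the pattern can change any number of times. Only their ratios are monotone.

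In Section \ref{tree} we prove a finiteness principle on trees that uses only this monotonicity. We impose a family of derived linear inequalities, each involving boundedly many of the given ones. Each has a rank, and higher ranks are allowed less slack. If several nearly active inequalities had nearly cancelling gradients, they would combine into a violated inequality of higher rank. Hence they have a common direction of descent, and this lets us cross an edge of the tree. The ranks follow Fefferman's ordering of labels \cite{F}. Lemma \ref{split} is a version, for arbitrary weights, of the support reductions in \cite{BM,JLO}.

In Section \ref{modified} we apply this result to a tree of overlapping balls. A similar tree is used in \cite{YYZ}, and a covering tree in \cite{FS}. In Section \ref{patch} we stop each time $w$ grows by a large factor, and between stopping times we apply the $C^m$ theory of \cite{FIL2,JLO}. The tree theorem is what allows infinitely many such steps with a fixed $k$.

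We make no attempt to optimize $k$. We also do not settle Israel's first form, with $O(\#E)$ functionals independent of the data, for general $m$ and $n$.

\section{Notation and Definitions}\label{notation}

Balls are open. If $B=B(x,r)$, then $\frac12B$ is the \textit{closed} ball with center $x$ and radius $r/2$. We put $D=\dim\PP$. The Taylor polynomial of $F$ at $x$ of degree $m-1$ is $J_xF$. The $L^2(B)$-orthogonal projection onto $\PP$, extended to $L^1(B)$, is $\pi_B$.

Selections belong to $W^{m,1}_{loc}$, and bounds on their derivatives hold almost everywhere. The value $F(x)$ is $\lim_{r\to0}\fint_{B(x,r)}F$. Existence of this limit is part of the assertion $F(x)\in K(x)$.

A point $x$ is \textit{regular} for a function $g\ge0$ if
\[
\sum_{j\ge0}2^{-jm}\fint_{B(x,2^{-j})}g<\infty.
\]
A set has \textit{capacity zero} if there is a nonnegative $g\in L^p$ for which none of its points is regular. These are the null sets of the Bessel capacity $C_{m,p}$; see \cite[Chapter 2]{AH}. If $mp>n$, H\"older's inequality shows that only the empty set has capacity zero.

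For a positive locally integrable $w$, put $\omega(B)=\operatorname{ess\,inf}_Bw$. We call $w$ an \textit{$A_1$ weight with constant $A_0$} if $\fint_Bw\le A_0\,\omega(B)$ for all balls $B$. For balls $B'\subset B$ of radii $r'$ and $r$, it follows that
\begin{equation}\label{doubling}
\omega(B)\le\omega(B')\le A_0(r/r')^n\omega(B).
\end{equation}

A \textit{controlled constant} depends only on $m,n,d,A_0$. We write $C$ for controlled constants, which may change from line to line. In Section \ref{tree} they depend only on $m,n,d$. In the deduction of the $L^p$ statements they may also depend on $p$.

\section{Background Material}

\begin{lem}[Rubio de Francia \cite{R}]\label{rdf}
If $1<p<\infty$ and $0\ne g\in L^p$ is nonnegative, there is an $A_1$ weight $w\ge g$ with $\|w\|_{L^p}\le2\|g\|_{L^p}$ and $A_0=A_0(n,p)$.
\end{lem}

\begin{proof}
Take $w=\sum_{j\ge0}(2\|\mathcal M\|)^{-j}\mathcal M^jg$, where $\mathcal M$ is the uncentered maximal operator and $\|\mathcal M\|$ is its norm on $L^p$.
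\end{proof}

\begin{lem}\label{poincare}
Let $w$ be an $A_1$ weight.
\begin{enumerate}
\item If $|\nabla^mF|\le w$ and $B'\subset B$ have radii $r/2$ and $r$, then $\sup_B|\pi_BF-\pi_{B'}F|\le Cr^m\omega(B)$.
\item If $|\nabla^mF|\le w$ and $x$ is regular for $w$, then $F(x)$ exists, and
\[
|F(x)-\pi_{B(x,r)}F(x)|\le C\sum_{j\ge0}(2^{-j}r)^m\omega(B(x,2^{-j}r)).
\]
\item For a ball $B$ and $M\ge0$, the set of $F$ with $|\nabla^mF|\le w$ and $\sup_B|\pi_BF|\le M$ is compact in $L^1_{loc}$. On this set, evaluation at any point regular for $w$ is continuous.
\end{enumerate}
\end{lem}

\begin{proof}
Part 1 follows from the Poincar\'e inequality $\fint_B|F-\pi_BF|\le Cr^m\fint_B|\nabla^mF|$. For part 2, sum part 1 over the balls $B(x,2^{-j}r)$. The values of the projections at $x$ converge. Their oscillations on these balls tend to zero by Markov's inequality, and so do their mean distances from $F$. Compactness in part 3 is Rellich's theorem; the bound on $\nabla^mF$ passes to distributional limits. By part 2, evaluation is a uniform limit of continuous maps.
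\end{proof}

\begin{lem}\label{necessary}
Let $|\nabla^mF|\le w$, where $w$ is an $A_1$ weight. If $\lambda$ is a difference supported on points regular for $w$, then $|\sum_x\lambda_x\cdot F(x)|\le C\int wW_\lambda$.
\end{lem}

\begin{proof}
Put $X_r=\sum_U\sum_{x\in U}\lambda_x\cdot\pi_{B(x_U,2kr)}F(x)$, where $U$ runs over the $r$-clusters. Then $X_r=0$ for large $r$, and $X_r\to\sum\lambda_x\cdot F(x)$ as $r\to0$. If the $2r$-cluster $U'$ contains $U$, then $B(x_U,2kr)\subset B(x_{U'},4kr)$. So Lemma \ref{poincare} gives
\[
|X_r-X_{2r}|\le C\sum_Ur^m\omega(B(x_U,r))\,|\lambda|_{U,r}.
\]
Sum over $r\in2^{\mathbb Z}$.
\end{proof}

We need one result from the $C^m$ theory. A \textit{shape field} on a finite set $Y\subset\R^n$ is a family of convex, possibly empty, sets $\Sigma(y,M)\subset\PP$, for $y\in Y$ and $M>0$, which increase with $M$. It is \textit{$C_*$-convex} if the following holds for all $y$, $M$ and $\delta>0$. Let $P_1,P_2\in\Sigma(y,M)$, and let $Q_1,Q_2$ be scalar polynomials of degree less than $m$ with $J_y(Q_1^2+Q_2^2)=1$. Suppose that
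\begin{equation}\label{wc}
|\partial^\alpha(P_1-P_2)(y)|\le M\delta^{m-|\alpha|},\qquad|\partial^\alpha Q_i(y)|\le\delta^{-|\alpha|}\qquad(|\alpha|<m,\ i=1,2).
\end{equation}
Then $J_y(Q_1^2P_1+Q_2^2P_2)\in\Sigma(y,C_*M)$.

\begin{thm}[{\cite{FIL2} for $d=1$; \cite[Theorem 2.4]{JLO}}]\label{shape}
There is $k^\#=k^\#(m,n,d)$ with the following property. Let $\Sigma$ be a $C_*$-convex shape field on a finite subset $Y$ of a closed cube $Q$ of side $\delta$. Let $z\in Y$ and $M_0>0$. Suppose that for each $S\subset Y$ with $\#S\le k^\#$ there are $P_y\in\Sigma(y,M_0)$, $y\in S$, with
\[
|\partial^\alpha(P_y-P_{y'})(y)|\le M_0|y-y'|^{m-|\alpha|}\qquad(y,y'\in S,\ |\alpha|<m).
\]
Then there are $P\in\Sigma(z,M_0)$ and $F\in C^m(Q,\R^d)$ such that $J_yF\in\Sigma(y,CM_0)$ for all $y\in Y$, and $|\nabla^i(F-P)|\le CM_0\delta^{m-i}$ on $Q$ for $0\le i\le m$. Here $C=C(m,n,d,C_*)$.
\end{thm}

\section{A Finiteness Principle on Trees}\label{tree}

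Let $T$ be a finite tree with root $o$. We write $v^+$ for the parent of $v$, and $u\le v$ if $u$ is $v$ or a descendant of $v$. Each vertex carries a ball $B_v=B(x_v,r_v)$, and $B_u\subset B_v$ whenever $u\le v$.

Let $e_1,\dots,e_d$ be the standard basis of $\R^d$. The polynomials $((y-x_v)/r_v)^\alpha e_l$ form a basis of $\PP$. List them in an order independent of $v$, with degrees $n_1\le\dots\le n_D$. Let $\|P\|_v$ be the $\ell^1$ norm of the coefficients of $P$ in this basis. For $\xi\in\PP^*$, let $\xi^v\in\R^D$ be the list of values of $\xi$ on the basis. The dual norm is $|\xi|_v=\max_i|\xi^v_i|$. For $u\le v$, the binomial theorem gives
\begin{equation}\label{transition}
\xi^v=N\Lambda\,\xi^u,\qquad\Lambda=\operatorname{diag}\big((r_u/r_v)^{n_i}\big),
\end{equation}
where $N$ and $N^{-1}$ are lower triangular, with entries bounded by $C$.

Fix arbitrary numbers $a_v>0$. A field $(P_v)_{v\in T}$ in $\PP$ is \textit{$M$-admissible} if $\|P_v-P_{v^+}\|_v\le Ma_v$ for all $v\ne o$.

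\begin{thm}\label{treethm}
There are $k$ and $C$, depending only on $m,n,d$, with the following property. Let $\K_v\subset\PP$ be convex for each $v\in T$. Suppose that for each set $S$ of at most $k$ vertices there is a $1$-admissible field with $P_v^S\in\K_v$ for $v\in S$. Then there is a $C$-admissible field with $P_v\in\K_v$ for all $v$.
\end{thm}

This $k$ is the one in the introduction. The proof occupies the rest of the section.

\subsection{Terminals and costs}

Replace $\K_v$ by the convex hull of the finitely many $P_v^S$ with $v\in S$. The hypothesis persists, and each $\K_v$ is now a compact polytope. It is defined by finitely many inequalities $\ell_\tau(P)\le0$, with $\ell_\tau$ affine and nonconstant. We call the indices $\tau$ the \textit{terminals} at $v$. Let $\T_v$ be the set of terminals at vertices $u\le v$.

For a real function $s$ on $\T_v$, let $\#s$ be the size of its support, and put $\ell_s=\sum s_\tau\ell_\tau$. Let $\xi(s)$ be the linear part of $\ell_s$. For $u\le v$, put $\xi_u(s)=\xi(s\mathbf 1_{\T_u})$. The \textit{cost} of $s$ is the semi-norm
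\[
c_v(s)=\sum_{u<v}a_u|\xi_u(s)|_u.
\]
If $t\ge0$ involves only terminals at vertices of $S$, then telescoping gives
\begin{equation}\label{basic}
\ell_t(P_v^S)\le\sum_{u<v}\xi_u(t)(P^S_{u^+}-P^S_u)\le c_v(t).
\end{equation}
In particular, if $t\ge0$, $\#t\le k$ and $\xi(t)=0$, then the constant $\ell_t$ is at most $c_v(t)$.

\subsection{Splitting}

\begin{lem}\label{chain}
For each $D\ge0$ there are $L$ and $R\ge1$ with the following property. Let $I_1<\dots<I_L$ be nonempty finite subsets of an ordered set. For $u$ in their union, let $|\eta|_u=\max_i\rho_i(u)|\eta_i|$ be a norm on $\R^D$. Suppose that $\rho_j(u)/\rho_i(u)$ is nonincreasing in $u$ whenever $i<j$. Then for any $\xi_1,\dots,\xi_L\in\R^D$ there are real $\beta_j$ with $\max|\beta_j|=1$ and
\[
\sum_j\beta_j\xi_j=0,\qquad\Big|\sum_{i\le j}\beta_i\xi_i\Big|_u\le R|\xi_j|_u\quad(u\in I_j,\ 1\le j\le L).
\]
\end{lem}

\begin{proof}
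The case $D=0$ is trivial. Let $L',R'$ work for $D-1$, and put $L=(6L')^{D+1}$. Divide each norm by $\rho_1(u)$. Then $\rho_1=1$, and the norms are nonincreasing in $u$. Let $q_j=\min_{u\in I_j}|\xi_j|_u$, which is attained at the last point of $I_j$.

In an interval of indices, call $j$ a \textit{record} if $q_j\le q_i$ for all earlier $i$ in that interval. Consider an interval of length $l\ge6L'$ with fewer than $3L'$ records. Some record is immediately followed by a run of at least $l/(6L')$ non-records, and $q$ is larger on this run than at that record. Starting from $\{1,\dots,L\}$, pass repeatedly to such a run. One of two cases occurs.

\textbf{Case 1:} We obtain $j_1<\dots<j_{D+1}$ with $q_{j_i}\le q_j$ whenever $j_i\le j\le j_{D+1}$. Take $\beta$ to be a linear dependence among the $\xi_{j_i}$. For $j_i<j\le j_{D+1}$ and $u\in I_j$, we have $|\xi_{j_i}|_u\le q_{j_i}\le|\xi_j|_u$. So the conclusion holds with constant $D+1$.

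\textbf{Case 2:} Some interval has at least $3L'$ records. We take $\beta$ supported on the first $3L'$ of them. The required bound at a record implies the bound on the run that follows it, since there the norms are smaller and $q$ is larger. So we may discard all other indices and assume $q_1\ge\dots\ge q_{3L'}$. Divide these indices into consecutive blocks $J_1,J_2,J_3$ of length $L'$.

Let a bar denote deletion of the first coordinate. Apply the induction hypothesis to the $\bar\xi_j$ on $J_1$, and again on $J_2$. The two resulting combinations of the $\xi_j$ lie on the first coordinate axis. Combining them gives $\beta$ on $J_1\cup J_2$ with $\max|\beta_j|=1$ and $\sum\beta_j\xi_j=0$. Its partial sums $\eta_j$ satisfy $|\bar\eta_j|_u\le R'|\xi_j|_u$ for $u\in I_j$. If their first coordinates satisfy $|\eta_{j,1}|\le R'q_j$ for all $j$, we are done.

Otherwise, let $j^*$ be the first index where this fails, and put $\eta=\eta_{j^*}$. From the last point of $I_{j^*}$ onward, $|\eta|_u=|\eta_{j^*,1}|$. For $i\in J_3$, put $z_i=\xi_{i,1}/\eta_{j^*,1}$. Then $|z_i|\le1$, and $|z_i\eta|_u=|\xi_{i,1}|\le q_i$ from that point onward. The vector $\tilde\xi_i=\xi_i-z_i\eta$ has first coordinate zero, and $|\tilde\xi_i|_u\le2|\xi_i|_u$ for $u\in I_i$. Apply the induction hypothesis to the $\tilde\xi_i$, obtaining coefficients $\tilde\beta_i$ on $J_3$. Put $Z=\sum\tilde\beta_iz_i$, so that $|Z|\le L'$.

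Use the coefficients $-Z\beta_j$ for $j\le j^*$, the coefficients $\tilde\beta_j$ on $J_3$, and zero elsewhere. The total sum vanishes. For $j\le j^*$ the partial sum is $-Z\eta_j$. Its norm at $u\in I_j$ is at most $L'R'|\xi_j|_u$; for $j=j^*$ we use $|Z\eta_{j^*,1}|\le L'q_{j^*}$. For $j>j^*$ the partial sum is
\[
\sum_{i\in J_3,\ i\le j}\tilde\beta_i\tilde\xi_i-\sum_{i\in J_3,\ i>j}\tilde\beta_iz_i\eta,
\]
whose norm at $u\in I_j$ is at most $(2R'+L')|\xi_j|_u$. The largest coefficient has absolute value at least $1$, and we divide by it.
\end{proof}

\begin{lem}\label{split}
Let $k_0=2^L$, with $L$ as in Lemma \ref{chain}. If $t\ge0$ on $\T_v$ and $\#t>k_0$, then $t=t'+t''$, where $t',t''\ge0$ have strictly smaller supports than $t$, and
\[
|\xi_u(t')|_u+|\xi_u(t'')|_u\le C|\xi_u(t)|_u\qquad\text{for all }u\le v.
\]
\end{lem}

\begin{proof}
Discard the terminals where $t=0$, and the vertices with no remaining terminal at or below them. Insert new vertices, each carrying the ball of its parent, until the tree below $v$ is binary and each terminal occupies its own leaf. This only adds inequalities to be proved.

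Since $\#t>2^L$, the sets $\T_u$ take more than $L$ values along the path from some leaf $u_0$ to $v$. Let $S_1\subsetneq\dots\subsetneq S_L$ be the first $L$ values. Let $I_j$ be the part of the path where $\T_u=S_j$, and put $\xi_j=\xi(t\mathbf 1_{S_j})$. By \eqref{transition}, in the coordinates of $u_0$ the norms along the path are comparable to those of Lemma \ref{chain}, with $\rho_i(u)=(r_{u_0}/r_u)^{n_i}$. Take $\beta$ from that lemma, and put $f=\sum\beta_j\mathbf 1_{S_j}$.

For $u\in I_j$ we have
\[
\xi_u(ft)=\sum_{i\le j}\beta_i\xi_i+\Big(\sum_{i>j}\beta_i\Big)\xi_j.
\]
On the path above $I_L$ we have $\xi_u(ft)=0$. For $u$ off the path, $f$ is constant on $\T_u$. Hence $|\xi_u(ft)|_u\le C|\xi_u(t)|_u$ in every case. Moreover $|f|\le L$. Also $\max f-\min f\ge1$, since each $\beta_j$ is the difference of two values of $f$. Take $t'=t\,(f-\min f)/(\max f-\min f)$ and $t''=t-t'$.
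\end{proof}

\subsection{Certificates}

Put $H=2^D$. The \textit{rank} of a nonempty set $\B\subset\{1,\dots,D\}$ is
\[
\rk\B=\sum_{b\in\B}2^{D-b}\in\{1,\dots,H-1\}.
\]
Of two different sets, the one containing the first index at which they differ has the larger rank. For $1\le h\le H$, define
\[
k_h=k_0(D+1)^h,\qquad\kappa_h=2-h/H,\qquad\gamma_1=1,\quad\gamma_{h+1}=c_*\gamma_h^D.
\]
The controlled constant $0<c_*<1$ is fixed in Lemma \ref{transport}. We prove Theorem \ref{treethm} with $k=k_H$.

Let $t\ge0$ on $\T_u$, with $\xi=\xi(t)\ne0$, and let $c\ge c_u(t)$. An \textit{$(\A,\gamma)$-frame} for $(t,c)$ at $u$ is a family $(s_b)_{b\in\A}$ of functions on $\T_u$ such that, for $b,b'\in\A$,
\[
|s_b|\le t,\qquad c_u(s_b)\le c,\qquad|\xi(s_b)|_u\le|\xi|_u,\qquad\xi(s_b)^u_{b'}=\gamma|\xi|_u\,\delta_{bb'}.
\]

\begin{defn}
The pair $(t,c)$ is a \textit{certificate of rank $h$ at $u$} if $\#t\le k_h$ and there is a set $\B$ of rank $h$ with the following properties. Put $b_0=\max\B$ and $\A=\B\setminus\{b_0\}$.
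\begin{description}
\item[(C1)] $|\xi^u_{b_0}|=|\xi|_u$, and $\xi^u_b=0$ for $b\in\A$.
\item[(C2)] $(t,c)$ has an $(\A,\gamma_h)$-frame at $u$.
\end{description}
\end{defn}

A positive multiple of a certificate is a certificate of the same rank. If $t\ge0$, $\#t\le k_0$ and $\xi(t)\ne0$, then $(t,c_u(t))$ is a certificate, with $\A=\emptyset$. For a certificate at $u$ and a vertex $v\ge u$, put
\[
c^v=c+\sum_{u\le u'<v}a_{u'}|\xi|_{u'}.
\]
Then $c^v\ge c_v(t)$.

\begin{lem}\label{transport}
If $(t,c)$ is a certificate of rank $h$ at $u$, and $v\ge u$, then $(t,c^v)$ has a $(\B',\gamma_{h+1})$-frame at $v$ for some $\B'$ with $\rk\B'\ge h$.
\end{lem}

\begin{proof}
Normalize $|\xi|_u=1$, and identify functionals with their coordinates at $u$. Put $\eta_b=\xi(s_b)$ for $b\in\A$, and $\rho_i(u')=(r_u/r_{u'})^{n_i}$. Define
\[
\mu_i=\max_{u\le u'\le v}\frac{\rho_i(u')}{\max_j\rho_j(u')|\xi_j|},\qquad\|\eta\|=\max_i\mu_i|\eta_i|.
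\]
Then $\mu_1\ge\dots\ge\mu_D\ge1$ and $\|\xi\|=1$. By \eqref{transition},
\begin{equation}\label{dominate}
|\eta|_{u'}\le C\|\eta\|\,|\xi|_{u'}\qquad(u\le u'\le v).
\end{equation}
Let $b_1$ be the least index maximizing $\rho_j(v)|\xi_j|$. By (C1), $b_1\le b_0$ and $b_1\notin\A$. For $i\le b_1$ the ratio $\rho_i/\rho_{b_1}$ is nondecreasing along the path. Therefore, with $\Lambda$ as in \eqref{transition},
\begin{equation}\label{top}
\mu_i=\rho_i(v)/|\Lambda\xi|_\infty\qquad(i\le b_1).
\end{equation}

We choose an index $b_2\le b_1$ outside $\A$, and a vector $\zeta_{b_2}$. If $\|\eta_b\|\le\mu_b$ for all $b\in\A$ with $b<b_1$, take $b_2=b_1$ and $\zeta_{b_2}=\xi$. Otherwise, let $b^*$ be the least such $b$ with $\|\eta_b\|>\mu_b$. Since $|\eta_{b^*}|_\infty\le1$, the maximum defining $\|\eta_{b^*}\|$ is attained at an index $b_2<b^*$. The frame condition gives $b_2\notin\A$. In this case take $\zeta_{b_2}=\eta_{b^*}/\|\eta_{b^*}\|$.

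In both cases put $\B_1=\{b\in\A:b<b_2\}\cup\{b_2\}$, and put $\zeta_b=\eta_b/\mu_b$ for $b\in\B_1\cap\A$. Then $\rk\B_1\ge h$, and $\|\zeta_b\|\le1$ for $b\in\B_1$. The matrix $(\mu_i\zeta_{b,i})_{b,i\in\B_1}$ is triangular, with diagonal entries $\gamma_h,\dots,\gamma_h,\pm1$. By \eqref{top}, the vectors $\Lambda\zeta_b/|\xi|_v$ have a minor of absolute value at least $\gamma_h^D/C$ in the coordinates $\B_1$.

Now $\Lambda\zeta_b=N^{-1}\zeta_b^v$. Since $N^{-1}$ is lower triangular, its minor with rows $\B_1$ and columns $\B'$ vanishes unless $\rk\B'\ge\rk\B_1$. By the Cauchy--Binet formula, the vectors $\zeta_b^v/|\xi|_v$ have a minor of absolute value at least $\gamma_h^D/C$ in the coordinates of some such $\B'$. Their entries are bounded, by \eqref{dominate}. Cramer's rule gives linear combinations of the $\zeta_b$ whose $\B'$-coordinates at $v$ are $\gamma_{h+1}|\xi|_v\delta_{bb'}$, and whose coefficients have absolute sum at most $Cc_*$.

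Each $\zeta_b$ equals $\xi(s)$, where $s$ is $t$ or a member of the given frame, multiplied by a number in $(0,1]$. Thus $|s|\le t$ and $c_u(s)\le c$. By \eqref{dominate}, also $c_v(s)\le Cc^v$ and $|\xi(s)|_v\le C|\xi|_v$. If $c_*$ is small, the corresponding combinations of these functions $s$ form the required frame.
\end{proof}

\subsection{Crossing an edge}

Fix $v\in T$ and $0\le\sigma\le1$. For a certificate $(t,c)$ at a vertex $u\le v$, write
\[
\hat c=c^v+\sigma a_v|\xi(t)|_v.
\]
Let $\Gamma(v,\sigma)$ be the set of $P\in\PP$ such that
\begin{equation}\label{safe}
\ell_t(P)\le\kappa_h\,\hat c
\end{equation}
for all such certificates, where $h$ is the rank. Directly from the definitions,
\begin{equation}\label{nest}
\Gamma(v^+,0)\subset\Gamma(v,1),\qquad\Gamma(v,0)\subset\K_v.
\end{equation}

There is a controlled constant $R$ such that every $P\in\Gamma(v,\sigma)$ satisfies
\begin{equation}\label{crude}
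\ell_t(P)\le R\big(c_v(t)+\sigma a_v|\xi(t)|_v\big)\qquad\text{if }t\ge0\text{ on }\T_v\text{ and }\#t\le k.
\end{equation}
Indeed, for $\#t\le k_0$ this holds with constant $2$, by \eqref{safe} if $\xi(t)\ne0$ and by \eqref{basic} if $\xi(t)=0$. The general case follows from at most $k$ rounds of Lemma \ref{split}.

Call a certificate \textit{tight} at $P$ if $\ell_t(P)\ge(\kappa_h-\frac1{2H})\hat c$. The next lemma is the central step.

\begin{lem}\label{nocancel}
There is a controlled constant $0<\theta<1$ with the following property. Let $\sigma>0$ and $P\in\Gamma(v,\sigma)$. Then every convex combination of the vectors $\xi(t)/|\xi(t)|_v$, taken over certificates tight at $P$, has $|\cdot|_v$-norm at least $\theta^H$.
\end{lem}

\begin{proof}
Suppose not. By Carath\'eodory's theorem and homogeneity, there are at most $D+1$ tight certificates $(t_i,c_i)$, of ranks $h_i$, such that the vectors $\xi_i=\xi(t_i)$ satisfy
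\[
\sum|\xi_i|_v=1,\qquad\Big|\sum\xi_i\Big|_v<\theta^H.
\]
Number them so that $\theta^{-h_i}|\xi_i|_v$ is largest for $i=1$, and put $h=h_1$. Then $|\xi_i|_v\le\theta^{h_i-h}|\xi_1|_v$, and so $\theta^H\le(D+1)\theta|\xi_1|_v$. Discard the certificates with $h_i>h$; each has $|\xi_i|_v\le\theta|\xi_1|_v$. The remaining ones satisfy
\[
\Big|\sum\xi_i\Big|_v\le(2D+1)\theta|\xi_1|_v.
\]

Put $\eta=D(2D+1)\theta/\gamma_H$. Fix $\theta$ so small that $(2R+2)\eta<1/(2H)$; in particular $\eta\le1/4$. Lemma \ref{transport} gives a $(\B',\gamma_{h+1})$-frame $(s_b)$ for $(t_1,c_1^v)$ at $v$, with $\rk\B'\ge h$. There are coefficients $\beta_b$ with $\sum|\beta_b|\le\eta$ such that, for
\[
t'=\sum t_i+\sum\beta_bs_b,\qquad\xi'=\xi(t'),
\]
the coordinates of $\xi'$ at $v$ vanish on $\B'$. Put $c'=\sum c_i^v+\eta c_1^v$. Then
\[
t'\ge\tfrac12t_1,\qquad\#t'\le k_{h+1},\qquad c_v(t')\le c',\qquad|\xi'|_v\le\tfrac12|\xi_1|_v.
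\]
Consequently $\hat c':=c'+\sigma a_v|\xi'|_v\le(1+\eta)\sum\hat c_i$.

Apply \eqref{crude} to $t_1\pm s_b\ge0$. Since $\ell_{t_1}(P)\ge0$, this gives $|\ell_{s_b}(P)|\le2R\hat c_1$. Tightness and $h_i\le h$ now yield
\begin{equation}\label{violate}
\ell_{t'}(P)\ge\Big(\kappa_{h+1}+\frac1{2H}-2R\eta\Big)\sum\hat c_i>\kappa_{h+1}\,\hat c'.
\end{equation}
The last inequality is strict because $\hat c_1\ge\sigma a_v|\xi_1|_v>0$.

If $\xi'=0$, then \eqref{violate} contradicts \eqref{basic}, since $\kappa_{h+1}\ge1$. Otherwise, choose $b'$ with $|(\xi')^v_{b'}|=|\xi'|_v$. Then $b'\notin\B'$. Put $\A'=\{b\in\B':b<b'\}$. The rank $h'$ of $\A'\cup\{b'\}$ exceeds $\rk\B'$, so $h'\ge h+1$. The functions
\[
\frac{\gamma_{h'}|\xi'|_v}{\gamma_{h+1}|\xi_1|_v}\,s_b\qquad(b\in\A')
\]
form an $(\A',\gamma_{h'})$-frame for $(t',c')$ at $v$. Thus $(t',c')$ is a certificate of rank $h'$ at $v$. Since $\kappa_{h'}\le\kappa_{h+1}$, \eqref{violate} contradicts \eqref{safe}.
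\end{proof}

\begin{lem}\label{cross}
For each $P\in\Gamma(v,1)$ there is $P'\in\Gamma(v,0)$ with $\|P-P'\|_v\le2\theta^{-H}a_v$.
\end{lem}

\begin{proof}
Let $\sigma>0$ and $P\in\Gamma(v,\sigma)$. By Lemma \ref{nocancel} and separation, there is $Y\in\PP$ with $\|Y\|_v\le1$ such that $\xi(t)(Y)\le-\theta^H|\xi(t)|_v$ for every tight certificate. Put $\delta=\theta^H/(8H)$. We claim that
\[
P+2\theta^{-H}\delta\sigma a_vY\in\Gamma(v,(1-\delta)\sigma).
\]
To check \eqref{safe} for a given certificate, write $e=\sigma a_v|\xi(t)|_v$. The right side of \eqref{safe} decreases by at most $2\delta e$. If the certificate is tight, the left side decreases by at least $2\delta e$. If it is not tight, the two sides differed by at least $\hat c/(2H)\ge e/(2H)$, and the left side increases by at most $e/(4H)$. Since $2\delta\le1/(4H)$, the claim follows.

Iterate, starting from $\sigma=1$. The numbers $\delta\sigma$ in the successive steps add up to $1$. So the iterates converge to the required $P'$.
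\end{proof}

\begin{proof}[Proof of Theorem \ref{treethm}]
Any $D+1$ of the inequalities defining $\Gamma(o,0)$ involve at most $(D+1)k_{H-1}=k$ terminals. By \eqref{basic}, they have a common solution. Finitely many of the inequalities define the compact set $\K_o$. Hence $\Gamma(o,0)\ne\emptyset$, by Helly's theorem. Choose $P_o$ in this set. Using \eqref{nest} and Lemma \ref{cross}, choose $P_v\in\Gamma(v,0)$ successively down the tree.
\end{proof}

\section{A Modified Selection Problem}\label{modified}

In this section and the next, $w$ is an $A_1$ weight and $E$ is a finite set of points regular for $w$. We fix $B_0=B(x_0,r_0)$ with $r_0\in2^{\mathbb Z}$ and $x_0\in E\subset\frac12B_0$. We assume either the hypothesis of Theorem \ref{weighted}(a), with $r_0=1$, or that of Theorem \ref{weighted}(c).

Let $\epsilon\in2^{\mathbb Z}$ be smaller than $r_0$ and than all distances between distinct points of $E$. Let $\mathcal D$ consist of the balls $B(x,r)$ with $x\in E$, $r\in2^{\mathbb Z}$ and $\epsilon\le r\le r_0$. Within $\mathcal D$, call $B(y,r/2)$ a \textit{successor} of $B(x,r)$ if $|x-y|\le r/2$.

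For a large controlled constant $C_0$, put
\[
e_\epsilon(x)=C_0\sum_{r\in2^{\mathbb Z},\ r\le\epsilon}r^m\omega(B(x,r)),\qquad K_\epsilon(x)=\{z:\dist(z,K(x))\le e_\epsilon(x)\}.
\]
By regularity, $e_\epsilon(x)\to0$ as $\epsilon\to0$.

\begin{prop}\label{core}
There are sets $\Pi(B)\subset\PP$, for $B\in\mathcal D$, with the following properties.
\begin{enumerate}
\item $\Pi(B_0)$ consists of one polynomial $P_o$. In case (a), $\sup_{B_0}|P_o|\le C\omega(B_0)$.
\item If $P\in\Pi(B)$ and $B'$ is a successor of $B$ of radius $r'$, there is $P'\in\Pi(B')$ with $\sup_{B'}|P-P'|\le C(r')^m\omega(B')$.
\item If $P\in\Pi(B(x,\epsilon))$, then $P(x)\in K_\epsilon(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T$ be the tree whose vertices are the finite chains of successors starting at $B_0$. Let $B_v$ be the last ball of the chain $v$, and put $a_v=C_0r_v^m\omega(B_v)$. The leaves are the vertices with $r_v=\epsilon$. At a leaf, put $\K_v=\{P:P(x_v)\in K_\epsilon(x_v)\}$. In case (a), put $\K_o=\{P:\|P\|_o\le C_0\omega(B_0)\}$. All other $\K_v$ equal $\PP$.

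It suffices to verify the hypothesis of Theorem \ref{treethm}. If $(P_v)$ is the resulting field, we then take $\Pi(B)=\{P_v:B_v=B\}$.

In case (a), given at most $k$ vertices, let $S$ be the set of centers of their balls. By Lemma \ref{poincare}, the field $P_v=\pi_{B_v}F^S$ has the required properties if $C_0$ is large.

In case (c), let $v_i$ be at most $k$ leaves, with centers $y_i$. The vectors $(P_{v_i}(y_i))_i$, over all $1$-admissible fields, form a convex set. Suppose that it misses $\prod K_\epsilon(y_i)$. Then there are $\mu_i\in\R^d$, not all zero, such that every $1$-admissible field satisfies
\[
\sum_i\mu_i\cdot P_{v_i}(y_i)\le\sum_i\min_{z\in K_\epsilon(y_i)}\mu_i\cdot z.
\]
Put $\xi_v(P)=\sum_{v_i\le v}\mu_i\cdot P(y_i)$. The left side above equals $\xi_o(P_o)+\sum_{v\ne o}\xi_v(P_v-P_{v^+})$. Taking the supremum, we find that $\xi_o=0$. So $\lambda_y=\sum_{y_i=y}\mu_i$ defines a difference, and
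\begin{equation}\label{dual}
0<\sum_{v\ne o}a_v|\xi_v|_v+\sum_ie_\epsilon(y_i)|\mu_i|\le\lambda[K]\le C\sum_r\sum_Ur^m\omega(B(x_U,r))\,|\lambda|_{U,r}.
\end{equation}

We estimate the last sum. For $r\le\epsilon$ the clusters are single points, and these terms contribute at most $(C/C_0)\sum e_\epsilon(y_i)|\mu_i|$. For $r>r_0$ there is one cluster, and it contributes zero.

Let $\epsilon<r\le r_0$. If $r_v=r/2$, the centers $y_i$ with $v_i\le v$ lie in $B_v$, and hence in a single $r$-cluster. So the functional $P\mapsto\sum_{y\in U}\lambda_y\cdot P(y)$ is the sum of the $\xi_v$ over the vertices belonging in this way to $U$. These vertices satisfy $|x_v-x_U|\le kr$. Therefore $|\lambda|_{U,r}\le C\sum|\xi_v|_v$, and $\omega(B(x_U,r))\le C\omega(B_v)$ for each of them. These terms contribute at most $(C/C_0)\sum a_v|\xi_v|_v$.

For large $C_0$, this contradicts \eqref{dual}.
\end{proof}

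\section{Patching the local solutions}\label{patch}

On a ball $B$, define $w_B=\omega(B)^{1/(2n)}w^{1-1/(2n)}$. Then $\omega(B)\le w_B\le w$ a.e. in $B$.

\begin{prop}\label{local}
There are controlled constants $C_1,C_2$ with the following property. For each $B=B(x,r)\in\mathcal D$ and $P\in\Pi(B)$, there is $F\in C^m(B,\R^d)$ such that $F(y)\in K_\epsilon(y)$ for $y\in E\cap\frac12B$, and a.e. in $B$,
\begin{align}
|\nabla^i(F-P)|&\le C_1r^{m-i}w_B\qquad(0\le i<m),\label{low}\\
|\nabla^mF|&\le C_2(2w-w_B).\label{high}
\end{align}
\end{prop}

The proof is by induction on $r$. For $r=\epsilon$ we take $F=P$. For the rest of this section, fix $B$ and $P$ with $r>\epsilon$, and assume the result for smaller balls. Let $A\ge2$ be a large controlled constant, to be chosen below. Constants written $C$ are independent of $A$, $C_1$ and $C_2$.

\subsection{Stopping balls}

Put $\nu=A^{2n}\omega(B)$. Let $Z$ be the closed set of points all of whose neighborhoods meet $\{w\le\nu\}$ in positive measure. Then $w>\nu$ a.e. off $Z$. If $A^{2n}>2^nA_0$, then \eqref{doubling} shows that $\dist(y,Z)<r/2$ for all $y\in\frac12B$.

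For $y\in E\cap\frac12B$, let $r_y$ be the largest element of $2^{\mathbb Z}$ not exceeding $\max\{\epsilon,\frac12\dist(y,Z)\}$. Put $B_y=B(y,r_y)$. Then $r_y\le r/2$ and $B_y\subset B$. Since $B(y,4r_y)$ meets $Z$, \eqref{doubling} gives
\begin{equation}\label{above}
\omega(B(y',s))\le C\nu\qquad\text{if }s\ge r_y\text{ and }|y'-y|\le s.
\end{equation}
If $r_y>\epsilon$, then $B_y$ misses $Z$, so $\nu\le\omega(B_y)\le C\nu$. Using \eqref{doubling} again, we obtain
\begin{equation}\label{gain}
r_y\le CA^{-2}r,\qquad Aw_B\le w_{B_y}\le CAw_B\ \text{ on }B_y\qquad(r_y>\epsilon).
\end{equation}

Go through $E\cap\frac12B$ in order of decreasing $r_y$. Keep a point unless it lies within distance $r_y/4$ of a point $y$ already kept. Let $Y$ be the set of kept points. Distinct $y,y'\in Y$ satisfy $|y-y'|>\frac14\max\{r_y,r_{y'}\}$.

The function $\max\{\epsilon,\frac12\dist(\cdot,Z)\}$ is $\frac12$-Lipschitz. So intersecting balls $B_y$ have comparable radii, and the $B_y$ with $y\in Y$ have bounded overlap. The usual construction gives smooth $\varphi_y\ge0$, supported in $\frac12B_y$, with
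\[
|\nabla^i\varphi_y|\le Cr_y^{-i}\quad(0\le i\le m),\qquad\sum_{y\in Y}\varphi_y\le1,\qquad\sum_{y\in Y}\varphi_y=1\ \text{ on }E\cap\tfrac12B.
\]

Fix a point $z$ with $|z-x|=r$, and put $P_z=P$.

\begin{lem}\label{tuples}
For each $S\subset Y$ with $\#S\le k^\#$ there are $P_y\in\Pi(B_y)$, $y\in S$, such that
\[
|\partial^\alpha(P_y-P_{y'})(y)|\le M_0|y-y'|^{m-|\alpha|}\qquad(y,y'\in S\cup\{z\},\ |\alpha|<m),
\]
where $M_0=C\nu$.
\end{lem}

\begin{proof}
For $s\in2^{\mathbb Z}$ with $\epsilon\le s\le r/2$, let $U_s(y)$ be the $s/(8k^\#)$-cluster of $S$ containing $y$. Its diameter is at most $s/8$. Attach to each such cluster $U$ the ball $B(x_U,s)$. At the scale $s=r$, use the single set $U_r(y)=S$, with ball $B$.

The ball of $U_{s/2}(y)$ is a successor of the ball of $U_s(y)$. Starting from $P$, use Proposition \ref{core} to choose one polynomial for each cluster at each scale. Write $P_{y,s}$ for the polynomial of $U_s(y)$. By the separation of $Y$, we have $U_s(y)=\{y\}$ for $s\le r_y$. So $P_y:=P_{y,r_y}$ belongs to $\Pi(B_y)$.

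Let $r_y\le s'<s\le r$. By \eqref{above}, $P_{y,s'}-P_{y,2s'}$ is bounded by $C\nu(s')^m$ on its ball of radius $s'$. It has degree less than $m$. Hence its $i$-th derivatives are at most $C\nu s's^{m-1-i}$ within distance $2s$ of $y$. Summing over $s'$ gives
\[
|\nabla^i(P_y-P_{y,s})|\le C\nu s^{m-i}\quad\text{within distance }2s\text{ of }y.
\]

For distinct $y,y'\in S$, take the least $s$ with $U_s(y)=U_s(y')$. Then $P_{y,s}=P_{y',s}$ and $s>\max\{r_y,r_{y'}\}$. Also $|y-y'|\le s\le C|y-y'|$. The assertion follows for this pair. For pairs containing $z$, take $s=r$.
\end{proof}

\subsection{A shape field}

The sets $\Pi(B_y)$ need not have the convexity required in Theorem \ref{shape}. We enlarge them by allowing smooth convex combinations.

Let $y\in Y$. For $M<M_0$, put $\Sigma(y,M)=\emptyset$. For $M\ge M_0$, let $\Sigma(y,M)$ be the set of $P'\in\PP$ with the following property. There are finitely many $P^l\in\Pi(B_y)$, and smooth $\theta_l\ge0$ on $B_y$ with $\sum\theta_l=1$, such that on $B_y$ the function $G=\sum\theta_lP^l$ satisfies
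\begin{equation}\label{rep}
\begin{aligned}
\sum_l|\nabla^i\theta_l|&\le(M/M_0)\,r_y^{-i}&&(1\le i\le m),\\
|\nabla^i(G-P')|&\le Mr_y^{m-i}&&(0\le i\le m).
\end{aligned}
\end{equation}
Put $\Sigma(z,M)=\{P\}$ for all $M$. These sets are convex and increase with $M$. Moreover $\Pi(B_y)\subset\Sigma(y,M_0)$.

\begin{lem}\label{convex}
The shape field $\Sigma$ on $Y\cup\{z\}$ is $C$-convex.
\end{lem}

\begin{proof}
There is nothing to prove at $z$. Let $y\in Y$, and let $P_1,P_2\in\Sigma(y,M)$ and $Q_1,Q_2$ be as in \eqref{wc}. We must show that
\[
P'=P_2+J_y\big(Q_1^2(P_1-P_2)\big)
\]
belongs to $\Sigma(y,CM)$. Let $G_1,G_2$ be the functions in \eqref{rep} for $P_1,P_2$.

There is a controlled constant $C'\ge1$ such that $Q_1^2+Q_2^2\ge\frac12$ on $B_y$ whenever $\delta>C'r_y$. If $\delta\le C'r_y$, then $|\nabla^i(P'-P_2)|\le CMr_y^{m-i}$ on $B_y$. In this case we may use $G_2$ for $P'$.

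Suppose that $\delta>C'r_y$. Put $\chi_j=Q_j^2/(Q_1^2+Q_2^2)$, so that $|\nabla^i\chi_j|\le C\delta^{-i}$ on $B_y$. Take $G=\chi_1G_1+\chi_2G_2$. Its coefficients are the products of the $\chi_j$ with the old coefficients. They satisfy the first line of \eqref{rep} with $CM$ in place of $M$, because $M\ge M_0$.

Put $f=\chi_1(P_1-P_2)$. Since $J_y\chi_1=J_y(Q_1^2)$, we have
\[
G-P'=\chi_1(G_1-P_1)+\chi_2(G_2-P_2)+(f-J_yf).
\]
By \eqref{wc}, $|\nabla^mf|\le CM$ on $B_y$. Taylor's theorem and the product rule now give the second line of \eqref{rep}, again with $CM$.
\end{proof}

\subsection{Proof of Proposition \ref{local}}

Apply Theorem \ref{shape} on the cube with center $x$ and side $2r$, using Lemmas \ref{tuples} and \ref{convex}. We obtain $F_0$ with $|\nabla^i(F_0-P)|\le C\nu r^{m-i}$ on $B$ for $0\le i\le m$, and with $J_yF_0\in\Sigma(y,CM_0)$ for $y\in Y$.

Let $G_y=\sum_l\theta_{y,l}P^{y,l}$ be the function in \eqref{rep} for $J_yF_0$. By Taylor's theorem, $|\nabla^i(G_y-F_0)|\le C\nu r_y^{m-i}$ on $B_y$. Let $F_{y,l}$ be the function given by the induction hypothesis for $B_y$ and $P^{y,l}$. Put $\psi_{y,l}=\varphi_y\theta_{y,l}$, so that $\sum_l|\nabla^i\psi_{y,l}|\le Cr_y^{-i}$. Define
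\[
F=\Big(1-\sum_y\varphi_y\Big)F_0+\sum_{y,l}\psi_{y,l}F_{y,l}.
\]
At a point $y'\in E\cap\frac12B$, this is a convex combination of values $F_{y,l}(y')$ with $y'\in\frac12B_y$. Hence $F(y')\in K_\epsilon(y')$.

Write $F-P=F'+F''$, where
\[
F'=F_0-P+\sum_y\varphi_y(G_y-F_0),\qquad F''=\sum_{y,l}\psi_{y,l}(F_{y,l}-P^{y,l}).
\]
By bounded overlap,
\[
|\nabla^iF'|\le C\nu r^{m-i}\le CA^{2n}r^{m-i}w_B\qquad(0\le i\le m).
\]
The terms of $F''$ with $r_y=\epsilon$ vanish. For the other terms we use \eqref{gain} and \eqref{low}. For $i<m$ they give
\[
|\nabla^iF''|\le CC_1\max_yr_y^{m-i}w_{B_y}\le CC_1A^{-1}r^{m-i}w_B,
\]
where the maximum is over the balls with $r_y>\epsilon$ that contain the point in question. Fix $A$ so large that $CA^{-1}\le\frac12$ here, and that $A^{2n}>2^nA_0$. Then fix $C_1\ge2CA^{2n}$. This proves \eqref{low}.

To prove \eqref{high}, consider a point in some $B_y$ with $r_y>\epsilon$. At almost every such point, $2w-Aw_B\ge0$. The terms of $\nabla^mF''$ in which no derivative falls on $\psi_{y,l}$ total at most $C_2(2w-Aw_B)$, since $\sum\psi_{y,l}\le1$. The remaining terms total at most $CC_1Aw_B$. Thus
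\[
|\nabla^mF|\le C_2(2w-Aw_B)+(CC_1A+CA^{2n})w_B.
\]
Since $A\ge2$, this is at most $C_2(2w-w_B)$ if $C_2\ge CC_1A+CA^{2n}$. At all other points, $|\nabla^mF|\le CA^{2n}w_B\le C_2(2w-w_B)$. This completes the induction. \qed

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{weighted}]
We may assume $E\ne\emptyset$.

\textit{Part (a).} Let $E'\subset E$ be finite, and let $\epsilon$ be small. Choose a maximal $\frac14$-separated subset $\{x_j\}$ of $E'$. Apply Propositions \ref{core} and \ref{local} with $B_0=B(x_j,1)$ and the set $E'\cap\frac12B_0$. We get a selection $F_j$ of $K_\epsilon$ on that set, with $|\nabla^iF_j|\le Cw$ on $B_0$ for $0\le i\le m$.

Patch the $F_j$ using smooth nonnegative functions that are supported in the balls $\frac12B(x_j,1)$, have bounded derivatives, and sum to $1$ on $E'$. The result is a selection of $K_\epsilon$ on $E'$ that lies in
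\[
\mathcal F=\{F:|\nabla^iF|\le Cw\text{ for }0\le i\le m\}.
\]
By Lemma \ref{poincare}, $\mathcal F$ is compact and the evaluations at points of $E$ are continuous on it. We have shown that the closed conditions $\dist(F(x),K(x))\le\delta$, for $x\in E$ and $\delta>0$, have the finite intersection property in $\mathcal F$. So some $F\in\mathcal F$ satisfies all of them.

\textit{Part (c).} Choose a finite $E_0\subset E$ such that every polynomial in $\PP$ vanishing on $E_0$ vanishes on $E$. Let $E'$ be finite, with $E_0\subset E'\subset E$, and let $\epsilon$ be small. Choose $B_0$ for $E'$ as in Section \ref{modified}. Let $\tilde F$ be the function from Proposition \ref{local} for $B_0$ and $P_o$. Take a standard cutoff $\chi$ that equals $1$ on $\frac12B_0$ and is supported in $B_0$. By \eqref{low} and \eqref{high}, the function $F=P_o+\chi(\tilde F-P_o)$ is a selection of $K_\epsilon$ on $E'$ with $|\nabla^mF|\le Cw$ on $\R^n$.

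Fix a ball $B$. By part 3 of Lemma \ref{poincare}, the values of $F-\pi_BF$ on $E_0$ are bounded independently of $E'$ and $\epsilon$. So are the values of $F$ on $E_0$, since the $K(x)$ are compact. After subtracting a polynomial that vanishes on $E$, we may therefore assume that $\pi_BF$ stays in a fixed bounded set. We conclude by compactness, as in part (a).

\textit{Part (b).} If $E$ is finite, replace each $K(x)$ by the convex hull of the finitely many values $F^S(x)$ with $x\in S$. So in either case we may assume that all $K(x)$ are compact. For a difference $\lambda$ supported on $S$, Lemma \ref{necessary} gives
\[
\lambda[K]\le\sum\lambda_x\cdot F^S(x)\le C\int wW_\lambda.
\]
Apply part (c) to the weight $Cw$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $w\ge g$ from Lemma \ref{rdf}. The points that are not regular for $w$ form a set of capacity zero. Remove them from $E$, and apply part (a) or (b) of Theorem \ref{weighted}.
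\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Let $F\in L^{m,p}$ satisfy $F(x)\in K(x)$ q.e. on $E$. Lemma \ref{rdf} gives an $A_1$ weight $w\ge|\nabla^mF|$ with $\|w\|_{L^p}$ arbitrarily close to, or less than, $2\|F\|_{L^{m,p}}$. By Lemma \ref{necessary}, $g=Cw$ is allowed in the first infimum. Conversely, if $g$ is allowed, we majorize it by Lemma \ref{rdf} and apply Theorem \ref{weighted}(c), after removing a set of capacity zero. In both steps a function that vanishes a.e. is first replaced by a positive function of small norm. This proves part 1.

Now let $mp>n$, and put $p'=p/(p-1)$. There are no exceptional sets. Each $W_\lambda$ belongs to $L^{p'}$, because its terms at scale $r$ have norm $O(r^{m-n/p})$ as $r\to0$ and vanish for large $r$. If $g$ is allowed in part 1, H\"older's inequality shows that $M=\|g\|_{L^p}$ is allowed in part 2.

Conversely, let $M$ be allowed in part 2. The set $\mathcal G=\{g\ge0:\|g\|_{L^p}\le M\}$ is convex and weakly compact. Suppose that no $g\in\mathcal G$ satisfies $\lambda_j[K]\le\int gW_{\lambda_j}$ for all members of some finite family. Separation in finite dimensions gives $c_j\ge0$ with
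\[
\sum c_j\lambda_j[K]>\sup_{g\in\mathcal G}\int g\sum c_jW_{\lambda_j}=M\Big\|\sum c_jW_{\lambda_j}\Big\|_{L^{p'}}.
\]
This contradicts the choice of $M$, applied to the differences $c_j\lambda_j$. By weak compactness, a single $g\in\mathcal G$ satisfies the inequalities for all differences.
\end{proof}

\begin{proof}[Proof of Corollary \ref{additive}]
Consider $\sum_S\int|\nabla^mF^S|^p\psi_S$, where each $F^S\in L^{m,p}$ is a selection on $S$. This expression is convex in the family $(F^S)$. It is affine and weak-$*$ continuous in $\psi$, which ranges over a weak-$*$ compact convex set. By the minimax theorem \cite{Fan}, the quantity in the corollary equals
\[
\inf_{(F^S)}\int\max_S|\nabla^mF^S|^p.
\]
This is at most $\|K\|^p_{L^{m,p}}$. By Theorem \ref{main}, it is at least $\|K\|^p_{L^{m,p}}/C$.
\end{proof}

\begin{rek}\label{sup}
No choice of $\psi$ depending only on $E$ works for all $K$. Take $m=n=d=1$ and $E=\{1,\dots,N\}$. For $i<j$, let $K(i)=\{0\}$ and $K(j)=\{1\}$, and let $K(x)=\R$ otherwise. Then $\|K\|^p_{L^{1,p}}=(j-i)^{1-p}$. The sum in Corollary \ref{additive} is at most $(j-i)^{-p}\sum_{S\ni i,j}\int_1^N\psi_S$. So a fixed $\psi$ would have to satisfy $j-i\le C\sum_{S\ni i,j}\int_1^N\psi_S$ for all $i<j$. Summing over all pairs gives $N^3\le Ck^2N$, which fails for large $N$.
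\end{rek}

\end{document}
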